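# Pointed Hopf algebras over Chevalley groups: a short uniform proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andruskiewitsch and Carnovale proved that a finite-dimensional pointed Hopf algebra over a finite simple Chevalley group is a group algebra, except possibly for $\mathrm{PSL}_2(q)$ with $q\equiv3\pmod4$. We give a short proof that treats all Lie types together and removes the exception. The new ingredients are two consequences of Radford's formulas for the antipode. A brief supplement settles the finite simple groups that remained open.

## 1. Introduction

Let $\Bbbk$ be an algebraically closed field of characteristic $0$. A finite group $G$ *collapses* if every finite-dimensional pointed Hopf algebra with group of grouplikes $G$ is isomorphic to $\Bbbk G$. Equivalently, the Nichols algebra $\mathcal B(V)$ is infinite-dimensional for every simple Yetter–Drinfeld module $V$ over $G$ [AFGV1, Lemma 1.4].

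**Known results.** It is conjectured that every non-abelian finite simple group collapses; see [AC]. This is known for:

- the alternating groups [AFGV1];
- the Tits group and the sporadic groups other than $Fi_{22}$, the Baby Monster $\mathbb B$ and the Monster $\mathbb M$ [AFGV2];
- the Suzuki and Ree groups [CC];
- the Chevalley groups not isomorphic to $\mathrm{PSL}_2(q)$ with $q\equiv3\pmod 4$ [AC].

The last item is the main theorem of [AC]. Its proof, the only one we know, rests on the six papers [ACG] and on [FGV]. It then runs through the Lie types and the conjugacy classes of their Weyl groups.

**What is new.** Sections 2–4 prove that theorem without the exception.

**Theorem A.** *Every finite simple Chevalley group collapses.*

Section 5, which is not needed for Theorem A, completes the conjecture.

**Theorem B.** *The finite simple Steinberg groups and the groups $Fi_{22}$, $\mathbb B$, $\mathbb M$ collapse. Hence, by the results above and the classification of finite simple groups, every non-abelian finite simple group collapses.*

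The simplification comes from two facts, valid for any non-abelian finite simple group. Suppose that $V$ is simple with support $X$ and that $\dim\mathcal B(V)<\infty$. Then:

1. Each $x\in X$ acts on $V_x$ by $-1$, and so has even order.
2. If $x,y,z\in X$ and $xyz=1$, then $x,y,z$ commute.

The first was known for real classes [AZ]. The second, combined with a theorem of Gow, handles all regular semisimple classes at once. In every other class we find a solvable subgroup that is too large.

We use two substantial general theorems on Nichols algebras, stated as (S) and (C) in Section 3. Both are also inputs to [AC], and neither concerns groups of Lie type. The proof of Theorem A uses no lemma of [AC] and no earlier collapse result for a simple group. We do not reprove the separate theorem of [AC] on racks with arbitrary cocycles.

**Standing hypothesis.** From now on, $G$ is a non-abelian finite simple group and $V=\bigoplus_{x\in X}V_x$ is a simple Yetter–Drinfeld module over $G$, supported on the conjugacy class $X$. We assume that $\mathcal B=\mathcal B(V)$ is finite-dimensional and seek a contradiction. The braiding is $c(v\otimes w)=x\cdot w\otimes v$ for $v\in V_x$.

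## 2. Two consequences of Radford's formulas

For any finite-dimensional Hopf algebra $A$ with antipode $S$, the following hold.

- **(R1)** [R1] There are a grouplike $a\in A$ and an algebra map $\alpha:A\to\Bbbk$ such that $S^4(h)=a(\alpha\rightharpoonup h\leftharpoonup\alpha^{-1})a^{-1}$ for all $h\in A$.
- **(R2)** [R2] If $\Lambda\ne0$ is a left integral of $A$, there is $\lambda\in A^*$ with $\lambda\big(S(\Lambda_{(2)})\Lambda_{(1)}\big)=\dim A$. This is the trace formula applied to the identity map.

We take $A=\mathcal B\#\Bbbk G$. For $v\in V_x$ and $g\in G$,
$$gvg^{-1}=g\cdot v,\qquad \Delta v=v\otimes1+x\otimes v,\qquad S(v)=-x^{-1}v,\qquad S^{-1}(v)=-vx^{-1}.$$
Since $G$ is perfect and the elements of $V$ are nilpotent, the counit is the only algebra map $A\to\Bbbk$. In particular, every left integral of $A$ is a right integral.

**Lemma 1.** *Each $x\in X$ acts on $V_x$ by $-1$. In particular, $x$ has even order.*

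*Proof.* By Schur's lemma, $x$ acts on $V_x$ by a scalar $\kappa$. We have $\kappa\neq1$, since otherwise a nonzero $v\in V_x$ would generate a polynomial subalgebra of $\mathcal B$.

By (R1), $S^4$ is conjugation by some $a\in G$. Since $S^4$ fixes $G$ pointwise, $a\in Z(G)=1$. But $S^2(v)=x^{-1}vx=\kappa^{-1}v$ for $v\in V_x$, so $\kappa^2=1$. ∎

**Lemma 2.** *For $n\ge1$, the space $\mathcal B^n$ is spanned by the elements $vb-x\cdot(bv)$, where $x\in X$, $v\in V_x$ and $b\in\mathcal B^{n-1}$.*

*Proof.* The rule $h\triangleright b=h_{(1)}\,b\,S^{-1}(h_{(2)})$ defines a left action of $A$ on itself. For $v\in V_x$ and $b\in\mathcal B$ it gives
$$v\triangleright b=vb-x\cdot(bv).$$
Thus $f(b)=b\triangleright1$ is a degree-preserving linear map $\mathcal B\to\mathcal B$ with $f(vb)=v\triangleright f(b)$. It suffices to show that $f$ is surjective, or equivalently injective.

The kernel of $f$ is a graded left ideal. If it is nonzero, choose a nonzero homogeneous $t\in\ker f$ of maximal degree. Then $Vt=0$, so $\Lambda=\sum_{g\in G}gt$ is a nonzero left integral of $A$. Moreover,
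$$\Lambda_{(1)}S^{-1}(\Lambda_{(2)})=\Lambda\triangleright1=0.$$
But $\Lambda$ is also a left integral of $A^{\mathrm{op}}$, whose antipode is $S^{-1}$. This contradicts (R2) for $A^{\mathrm{op}}$, because $\dim A\neq0$ in $\Bbbk$. ∎

We apply Lemma 2 in degree three. The study of cubic relations through braid orbits on triples goes back to [HLV], and the identity (2) below is a case of Zagier's factorization [Z].

**Proposition 3.** *If $x,y,z\in X$ and $xyz=1$, then $x,y,z$ commute.*

*Proof.* If two entries of such a triple commute, then all three do. Let $M\subseteq V^{\otimes3}$ be the sum of the spaces $V_x\otimes V_y\otimes V_z$ over the noncommuting triples with $xyz=1$. These summands all have the same dimension. Suppose that $M\ne0$.

The operators $c_1=c\otimes1$ and $c_2=1\otimes c$ preserve $M$ and the complement spanned by the other triples. Put $\rho=c_2c_1$ and $\delta=c_1c_2c_1=c_2c_1c_2$. By Lemma 1,
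$$\rho(u\otimes v\otimes w)=-x\cdot(v\otimes w\otimes u)\qquad(u\in V_x).$$
Hence $\delta^2=\rho^3=-1$ on $M$. From now on, all operators are restricted to $M$.

*Step 1: the cubic relations.* The cubic relations of $\mathcal B$ in $M$ form the kernel of the quantum symmetrizer
$$\Omega=(1+c_1+c_2c_1)(1+c_2)=(1+c_2+c_1c_2)(1+c_1).$$
So Lemma 2 gives
$$M=(1+\rho)M+\ker\Omega.\tag{1}$$
Let $K_i=\ker(1+c_i)$. Both spaces lie in $\ker\Omega$, and $K_1\cap K_2=0$ because $\rho=1$ on this intersection. The braid relation gives
$$(1+c_1+c_2c_1)(1-\rho)=(1-\delta)(1+c_1).\tag{2}$$
Since $1-\rho$ and $1-\delta$ are invertible, the kernel of $1+c_1+c_2c_1$ has dimension $\dim K_1$. Therefore $\dim\ker\Omega\le\dim K_1+\dim K_2$, and so $\ker\Omega=K_1\oplus K_2$.

From $c_1\rho=\rho c_2$ we get $K_1=\rho K_2$, and hence $K_2\subseteq(1+\rho)M+K_1$. Thus (1) becomes
$$M=(1+\rho)M+K_1.\tag{3}$$

*Step 2: a dimension count.* The operator $\rho$ permutes the summands of $M$ in orbits of length $3$, since a fixed summand would have $x=z$. As $\rho^3=-1$, the cokernel of $1+\rho$ has dimension $\frac13\dim M$. By (3),
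$$\dim K_1\ge\tfrac13\dim M.$$

The operator $c_1$ permutes the summands by $(x,y,z)\mapsto(xyx^{-1},x,z)$. Its orbits have length at least $3$, because $xy\ne yx$. An eigenvector supported on one orbit is determined by its component in one summand. The inequality therefore forces every orbit to have length $3$, and every vector in a summand to be a component of a $(-1)$-eigenvector. Thus $c_1^3=-1$ on $M$, and by conjugacy $c_2^3=-1$.

*Step 3: the sign is wrong.* Take a triple $(x,y,z)$ occurring in $M$. Since the orbits have length $3$, we have $xyx=yxy$ and $yzy=zyz$. So $x,y,z$ are conjugate in $H=\langle x,y\rangle$. Put $d=xyx$. The element $d^2=(xy)^3=z^{-3}$ is central in $H$, and therefore equals $x^{-3}$.

Take $0\ne v\in V_x$ and put $w=d\cdot v\in V_y$. Lemma 1 gives $d\cdot w=-v$, and then $xy\cdot v=-w$ and $yx\cdot w=v$. Applying $c$ three times,
$$v\otimes w\ \mapsto\ x\cdot w\otimes v\ \mapsto\ -xy\cdot v\otimes x\cdot w\ \mapsto\ -yx\cdot w\otimes xy\cdot v=v\otimes w.$$
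This contradicts $c_1^3=-1$. ∎

## 3. Restrictions from subgroups

Let $H$ be a finite group and $W$ a Yetter–Drinfeld module over $H$. Assume that $\operatorname{supp}W$ generates $H$ and that $\dim\mathcal B(W)<\infty$.

**(S)** (Andruskiewitsch–Heckenberger–Vendramin [AHV, Theorem 1.2].) *Suppose that $H$ is solvable and non-abelian, and that $\operatorname{supp}W$ is a single conjugacy class $Y$. Then the rack $Y$ is either $\operatorname{Aff}(\mathbb F_k,\zeta)$, where $k\in\{3,4,5,7\}$ and $\zeta$ generates $\mathbb F_k^\times$, or the class of transpositions or of $4$-cycles in $S_4$.*

The inner group of the rack $Y$ is $H/Z(H)$. We use only that $|Y|\le7$ and that $H/Z(H)$ belongs to the list
$$\mathcal L=\{S_3,\ A_4,\ \mathbb F_5\rtimes\mathbb F_5^\times,\ \mathbb F_7\rtimes\mathbb F_7^\times,\ S_4\}.$$

**(C)** (Heckenberger–Vendramin [HV].) *Suppose that $\operatorname{supp}W$ is the union of two distinct conjugacy classes that do not commute elementwise. Then one of them has at most two elements.*

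This consequence of the rank two classification underlies the "type C" criterion of [ACG, III].

Both statements apply to subgroups $H\le G$ generated by an $H$-stable subset $Y\subseteq X$, because $\mathcal B(\bigoplus_{y\in Y}V_y)$ embeds in $\mathcal B$.

To produce such subgroups, take $D\subseteq P\le G$ and repeatedly replace $P$ by the normal closure of $D$ in it. The process stops at the *subnormal closure* $H$ of $D$ in $P$. This subgroup is subnormal in $P$ and is generated by the $H$-conjugates of $D$. It maps onto every quotient of $P$ that is generated by the conjugates of the image of $D$.

We will also use that a subnormal subgroup containing one Sylow $\ell$-subgroup contains all of them.

**Lemma 4.** *Let $P\le G$ contain $x\in X$, and let $\pi:P\to\bar P$ be an epimorphism with solvable kernel.*

*(a) If $\bar P\ne1$ is solvable, centreless and generated by the conjugates of $\pi(x)$, then $\bar P\in\mathcal L$.*

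*(b) If $\pi(x)$ is a nontrivial $2$-element, then $\bar P$ is neither $\mathrm{PSU}_3(2)$ nor $\mathrm{PSL}_2(2^k)$ with $k\ge2$.*

*Proof.* (a) Apply (S) to the subnormal closure $H$ of $x$ in $P$. The group $\bar P$ is a quotient of $H/Z(H)\in\mathcal L$. Every non-abelian quotient of a member of $\mathcal L$ is again in $\mathcal L$.

(b) In $\mathrm{PSL}_2(2^k)$, the element $\pi(x)$ is a reflection in a dihedral subgroup of order $2(2^k+1)$. In $\mathrm{PSU}_3(2)=\mathbb F_3^2\rtimes Q_8$, it lies in the Frobenius group $\mathbb F_3^2\rtimes\langle\pi(x)\rangle$. Neither subgroup is in $\mathcal L$, which contradicts (a) applied to its preimage. ∎

## 4. Proof of Theorem A

Write $G=\mathbf G^F/Z(\mathbf G^F)$. Here $\mathbf G$ is a simple, simply connected algebraic group in characteristic $p$, with root system $\Phi$ of rank $r$, and $F$ is the Frobenius map of an $\mathbb F_q$-structure. That $G$ is untwisted will be used only once, in §4.3. Standard facts on these groups can be found in [GLS].

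We regard $\mathrm{PSL}_3(2)$ as $\mathrm{PSL}_2(7)$. The other groups with $q=2$ and $r\le2$ are not simple, so
$$q=2\ \Longrightarrow\ r\ge3.\tag{4}$$
Since $Z(\mathbf G^F)$ is a $p'$-group, we identify $p$-subgroups of $\mathbf G^F$ with their images in $G$. A $p$-element commutes with an element of $G$ if and only if it commutes with a lift of that element.

We need two elementary facts on roots.

- **(Φ1)** *If $\Psi\subsetneq\Phi$ is stable under its own reflections, then $\Phi\setminus\Psi$ spans $\mathbb R\Phi$.* Indeed, the span is stable under all reflections, and the Weyl group acts irreducibly.
- **(Φ2)** *At least $4r-2$ roots are not orthogonal to a given root $\beta$.* Indeed, these roots span $\mathbb R\Phi$ by (Φ1). Apart from $\pm\beta$, they fall into quadruples $\pm\alpha,\pm s_\beta\alpha$. Each quadruple spans a plane containing $\beta$, so there are at least $r-1$ of them.

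Fix $x\in X$ and let $x=su$ be its decomposition into commuting $p'$- and $p$-parts. There are three cases.

### 4.1. The order of $C_G(x)$ is prime to $p$

The order $n$ of $x$ is even, so $p$ is odd.

By Gow's theorem [G, Theorem 2], there are $y,z\in X$ with $xyz=1$. We recall the argument. The number of triples in $X^3$ with product $1$ is
$$\frac{|X|^2}{|G|}\sum_{\chi\in\operatorname{Irr}G}\frac{|X|}{\chi(1)}\,\chi(x)^3.$$
Since $|X|_p=|G|_p$, each term vanishes modulo a prime above $p$ unless $\chi$ has $p$-defect zero. The Steinberg character is the only such character, and its value at $x$ is $\pm1$. So the sum is nonzero.

By Proposition 3, $x,y,z$ commute. The involutions $x^{n/2},y^{n/2},z^{n/2}$ have product $1$, so they are the three nontrivial elements of a Klein four-group $E$.

**Rank one.** Let $G=\mathrm{PSL}_2(q)$. If $n>2$, then $C_G(x)$ is cyclic and cannot contain $E$. So $X$ is the unique class of involutions.

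If $q\equiv1\pmod4$, then $x$ lies in a subgroup $\mathbb F_q\rtimes\{\pm1\}$, contrary to Lemma 4(a). If $q\equiv3\pmod4$, then $x$ is a reflection in a dihedral group of order $q-1$, and Lemma 4(a) forces $q=7$. But $\mathrm{PSL}_2(7)$ contains $S_4$, whose two classes of involutions have sizes $3$ and $6$. This contradicts (C).

**Higher rank.** Let $r\ge2$. For $1\ne e\in E$, let $L_e$ be the subgroup generated by the $p$-elements of $C_G(e)$. It is a central product of groups of Lie type in characteristic $p$, each of which is quasisimple, $\mathrm{SL}_2(3)$ or $\mathrm{PSL}_2(3)$ [GLS, §4.2].

Also $L_e\neq1$. Indeed, all roots take the values $\pm1$ on a lift of $e$. Among three roots $\alpha,\beta,\alpha+\beta$, one must take the value $1$.

*Claim: $x^2$ and $y^2$ centralize $L_e$.*

Put $C=C_G(e)$ and $O=O_{p'}(C)$. We first show that $\langle x,y\rangle\le O$. Since $\langle x,y\rangle=\langle y,z\rangle=\langle z,x\rangle$, we may assume that $e=x^{n/2}$. Then $x$ and $y$ are not conjugate in $C$, because $y^{n/2}\ne e$.

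Let $K$ be the subnormal closure of $\{x,y\}$ in $C$, and suppose that $p$ divides $|K|$. Then $p$ divides the sizes of both classes $x^K$ and $y^K$, so they commute elementwise by (C). Thus $K$ is the product of the normal $p'$-subgroups $\langle x^K\rangle\le C_G(y)$ and $\langle y^K\rangle\le C_G(x)$, a contradiction. So $K$ is a subnormal $p'$-subgroup of $C$, and $K\le O$.

Now let $L$ be a factor of $L_e$. It is subnormal in $LO$, contains a Sylow $p$-subgroup of $LO$, and is generated by $p$-elements. Hence $L$ is normal in $LO$, and $[O,L]\le O_{p'}(L)$. If $L$ is quasisimple, then $O$ centralizes $L/Z(L)$ and hence $L$. Otherwise $p=3$, and $O$ induces a $3'$-subgroup of $A_4\le S_4=\operatorname{Aut}L$. Such a subgroup has exponent at most $2$. The claim follows.

Choose $g\in L_{x^{n/2}}$ of order $p$. Both $x^2$ and $x^{n/2}$ centralize $g$, but $x$ does not. Hence $4\mid n$, and
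$$E\le\langle x^2,y^2\rangle\le N:=N_G(\langle g\rangle).$$
Put $R=O_p(N)$. By the Borel–Tits theorem [GLS, §3.1], $C_N(R)\le R$. By coprime action, $R$ is generated by the subgroups $C_R(e)\le L_e$ for $1\ne e\in E$. So the $p'$-element $x^2$ centralizes $R$, and therefore $x^2=1$. This contradicts $4\mid n$.

### 4.2. The prime $p$ divides $|C_G(x)|$, and $s\ne1$

Lift $s$ to $\mathbf G^F$. Its centralizer $\mathbf C$ in $\mathbf G$ is connected and reductive. Choose an $F$-stable Borel subgroup of $\mathbf C$ containing $u$, and an $F$-stable maximal torus in it. With respect to this torus, $\mathbf C$ has root system
$$\Psi=\{\alpha\in\Phi:\alpha(s)=1\},$$
and the Borel subgroup gives a positive system $\Psi^+$. By assumption, $\emptyset\ne\Psi\ne\Phi$.

The map $F$ acts on $\mathbb R\Phi$ as $q\varphi$, where $\varphi$ is an isometry preserving $\Phi$ and $\Psi^+$. The fixed space $\mathfrak a$ of $\varphi$ contains $\lambda_0=\sum_{\beta\in\Psi^+}\beta^\vee$. Choose $\lambda\in\mathfrak a$ near $\lambda_0$ so that it is positive on $\Psi^+$ and is orthogonal only to those roots that are orthogonal to all of $\mathfrak a$. Put
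$$\Gamma=\{\alpha\in\Phi\setminus\Psi:(\alpha,\lambda)>0\},\qquad R=\langle\mathbf U_\alpha:(\alpha,\lambda)>0\rangle^F,$$
where the $\mathbf U_\alpha$ are the root subgroups. The set $\Gamma$ is nonempty by (Φ1). The $p$-group $R$ contains $u$, is normalized by $s$, and satisfies $|R:C_R(s)|=q^{|\Gamma|}$.

By coprime action, $[R,s,s]=[R,s]$ and $R=C_R(s)[R,s]$. So $H=[R,s]\langle x\rangle$ is a non-abelian solvable group generated by $x^H$. Now (S) gives
$$q^{|\Gamma|}\le|s^H|\le|x^H|\le7.$$

If $\gamma\in\Gamma$ has a $\varphi$-orbit of length $j$, then $1\ne\gamma(s)\in\mathbb F_{q^j}^\times$, so $q^j\ge3$. Hence $\Gamma$ is a single orbit. The orthogonal projection onto $\mathfrak a$ therefore maps $\Phi\setminus\Psi$ into a line, and (Φ1) gives $\mathfrak a=\mathbb R\lambda_0$. It follows that $\varphi$ is transitive on the simple roots of $\Psi$. Thus $\Psi$ has type $kA_1$ or $kA_2$ for some $k$.

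Call $(\alpha,\lambda_0)$ the *level* of $\alpha$. The simple roots of $\Psi$ have level $2$. The roots in $\Gamma$ have a common level $m>0$, and the other roots outside $\Psi$ have level $0$ or $-m$.

Let $\gamma\in\Gamma$ and let $\beta$ be a simple root of $\Psi$. Then $\gamma+\beta$ is not a root, since it would lie outside $\Psi$ and have level $m+2$. So $(\gamma,\beta)\ge0$. For some $\beta$ the inequality is strict, and then $\gamma-\beta$ is a root outside $\Psi$ of level $m-2$. Hence $m\le2$.

The sum $\sigma$ of the roots in $\Gamma$ is fixed by $\varphi$, so $(\sigma,\beta^\vee)\ge1$ for every simple root $\beta$ of $\Psi$. Therefore
$$2|\Gamma|\ge(\sigma,\lambda_0)\ge\begin{cases}k&\text{in type }kA_1,\\4k&\text{in type }kA_2.\end{cases}\tag{5}$$

*Suppose that $\Gamma=\{\gamma\}$.* By (5), $\Psi$ has type $A_1$ or $2A_1$. Type $A_1$ is impossible, because $\gamma\in\mathbb R\lambda_0$ and $\gamma\notin\Psi$. The roots of nonzero level now lie in the plane $\mathbb R\Psi$, so $r=2$ by (Φ1).

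The two simple roots of $\Psi$ are orthogonal and of equal length, and their sum is not a root. So $\mathbf G^F=\mathrm{Sp}_4(q)$, the set $\Psi$ consists of the long roots, and $s^2=1$. The two eigenspaces of $s$ are defined over $\mathbb F_q$. Thus $F$ preserves each factor of $\mathbf C=\mathrm{SL}_2\times\mathrm{SL}_2$, contradicting the transitivity of $\varphi$.

*Suppose that $|\Gamma|=2$.* Then $q=2$, and $u\ne1$ by Lemma 1. Let $L\le G$ be the image of the subgroup generated by the $2$-elements of $\mathbf C^F$. By (5), $L/Z(L)$ is $\mathrm{PSL}_2(2^k)$ or $\mathrm{PSU}_3(2)$. Lemma 4(b), applied to the map $\langle s\rangle L\to L/Z(L)$ that kills $s$, gives $\Psi=\{\pm\beta\}$. Exactly six roots are then not orthogonal to $\beta$. This contradicts (Φ2) and (4).

### 4.3. The element $x$ is unipotent

Here $p=2$ by Lemma 1. Let $U$ be the standard Sylow $2$-subgroup of $G$. Each $F$-orbit $I$ of simple roots gives a minimal parabolic overgroup of the Borel subgroup. Its $2$-elements generate a group $P_I=Q_I\rtimes L_I$ containing $U$, where $Q_I$ is the unipotent radical. The groups $P_I$ generate $G$. Since $G$ is untwisted,
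$$L_I\cong\mathrm{SL}_2(q^{|I|}).\tag{6}$$

Suppose that $X\cap U\subseteq Q_I$ for every $I$. Then $X\cap U=X\cap Q_I$ is normalized by every $P_I$, and so generates a nontrivial normal $2$-subgroup of $G$. This is impossible, so we may assume that $x\in U\setminus Q_I$ for some $I$. Lemma 4(b) then gives $q=2$, $I=\{\beta\}$ and $L_I\cong S_3$.

The subnormal closure $H$ of $x$ in the solvable group $P_I$ maps onto $S_3$. By (S), $H/Z(H)$ is $S_3$ or $S_4$, so $H$ has at most four Sylow $3$-subgroups. Being subnormal, $H$ contains all Sylow $3$-subgroups of $P_I$. For $\tau\in L_I$ of order $3$, this means that
$$|Q_I:C_{Q_I}(\tau)|\le4.$$

In $\langle\mathbf U_{\pm\beta}\rangle$, the element $\tau$ is conjugate to $\beta^\vee(\omega)$, where $\omega$ has order $3$. The latter acts on $\mathbf U_\alpha$ by $\omega^{(\alpha,\beta^\vee)}$. Since $r\ge3$ by (4), we have $|(\alpha,\beta^\vee)|\le2$, so this action is nontrivial whenever $(\alpha,\beta)\ne0$. By (Φ2), at least $2r-2\ge4$ positive roots $\alpha\ne\beta$ have this property. Hence $|Q_I:C_{Q_I}(\tau)|\ge16$, a contradiction.

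This proves Theorem A. ∎

## 5. Proof of Theorem B

**Steinberg groups.** Section 4 applies unchanged, except that (6) fails for one orbit $I$ when $G$ is a unitary group of odd dimension. For that orbit, $L_I/Z(L_I)\cong\mathrm{PSU}_3(q)$. It remains to exclude the case in which $q$ is even and $x\in P_I$ maps to a nontrivial $2$-element $\bar x$ of this group. By Lemma 4(b), $q>2$.

If $\bar x$ is an involution, it lies in a subgroup $\mathrm{SL}_2(q)$, contrary to Lemma 4(b). So $\bar x$ has order $4$. All elements of order $4$ are conjugate under $\mathrm{PGU}_3(q)$. If $q$ is an odd power of $2$, then $\bar x$ lies in a subgroup $\mathrm{PSU}_3(2)$, again contrary to Lemma 4(b).

Otherwise $\mathrm{PGU}_3(q)=\mathrm{PSU}_3(q)$, so the class of $\bar x$ contains every noncentral element of a Sylow $2$-subgroup $\bar U$. We have $\bar U/Z(\bar U)\cong\mathbb F_{q^2}$, and two elements of $\bar U$ commute exactly when their images are linearly dependent over $\mathbb F_q$.

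Choose four elements with pairwise independent images, and lift them to $P_I$-conjugates of $x$. These four elements of $X$ are pairwise noncommuting, and pairwise nonconjugate in the subgroup they generate. The existence of such a quadruple implies $\dim\mathcal B(V)=\infty$, by the general "type F" criterion [ACG, I, Theorem 2.8].

**The three sporadic groups.** By [AFGV2, Table 1] and [FV, Appendix], only the following classes remain. We write $m=|C_G(x)|$. The character degrees are from [At].

| $G$ | Orders of $x$ | $m$ | Nontrivial character degrees |
|---|---|---|---|
| $Fi_{22}$ | $22$ | $22$ | $78$ (once), all others $\ge429$ |
| $\mathbb B$ | $46$ | $46$ | $\ge4371$ |
| $\mathbb M$ | $32,46,92,94$ | $\le184$ | $\ge196883$ |

For fixed $x$, the number of pairs $(y,z)\in X^2$ with $xyz=1$ is at least
$$\frac{|G|}{m^2}(1-\epsilon),\qquad\text{where }\ \epsilon=\sum_{\chi\ne1}\frac{|\chi(x)|^3}{\chi(1)}.$$
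We have $\sum_\chi|\chi(x)|^2=m$. For $\mathbb B$ and $\mathbb M$ this gives $\epsilon\le184^{3/2}/4371<0.9$.

For $Fi_{22}$, the character of degree $78$ is rational because it is unique. So its value at $x$ is an integer of absolute value at most $4$. If that absolute value is $4$, then $\epsilon\le64/78+5^{3/2}/429$. Otherwise $\epsilon\le27/78+21^{3/2}/429$. In both cases $\epsilon<0.9$.

Thus in each group there are more than $|G|/(10m^2)>m$ pairs. One of them has $y\notin C_G(x)$, contradicting Proposition 3. ∎
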